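\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{Corollary}[lemma]{Corollary}
\newtheorem{Proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{Definition}[lemma]{Definition}
\newtheorem{Remark}[lemma]{\sc Remark}
\newtheorem{Example}[lemma]{\sc Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\oC}{\overline{C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\secat}{secat}
\DeclareMathOperator{\relcat}{relcat}
\DeclareMathOperator{\msecat}{msecat}
\DeclareMathOperator{\mrelcat}{mrelcat}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\MTC}{MTC}

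\title{Curved convolution algebras and rational topological complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the topological complexity of the rationalization of a simply connected finite complex equals its module approximation $\MTC$. This is the counterpart for topological complexity of Hess's theorem on Lusternik--Schnirelmann category. We deduce that rational topological complexity is additive on products, and so satisfies Ganea's conjecture. We also show that it agrees with monoidal topological complexity, which is the rational case of the Iwase--Sakai conjecture. The same results hold for the sequential topological complexities. We regard the sections of a fibrewise join as the Maurer--Cartan elements of a curved absolute $\mathcal{L}_\infty$-algebra, and we obtain one as the fixed point of a vector field constructed by linear algebra. The method shows more generally that the rational relative category of any map is a module invariant.
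\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\textbf{Global picture.} The \textit{sectional category} of a fibration is the least $m$ for which the base can be covered by $m+1$ open sets that carry local sections. It was introduced by A. Schwarz in \cite{Sch66}, who showed that such a cover exists exactly when the fibrewise join of $m+1$ copies of the fibration has a global section. For the inclusion of a point in a space $X$, one gets the Lusternik--Schnirelmann category $\cat(X)$. For the diagonal $X \to X \times X$, one gets the \textit{topological complexity} $\TC(X)$ of M. Farber \cite{Far03}, which measures how many continuous rules are needed to plan motions in $X$. The diagonals $X \to X^r$ give the sequential versions $\TC_r(X)$ of Y. Rudyak \cite{Rud10}.

\medskip

After rationalization, a section of the join becomes a retraction of commutative dg algebras, that is, a rational solution of a system of polynomial equations. Asking only for a retraction of dg modules gives a linear system, and hence a more tractable lower bound. K. Hess proved in \cite{Hes91} that for Lusternik--Schnirelmann category this bound is exact. Together with the work of B. Jessup \cite{Jes90}, this settled Ganea's conjecture for rational spaces. It later allowed Y. F\'elix, S. Halperin and J.-M. Lemaire to prove that rational category is additive \cite{FHL98}.

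\medskip

\textbf{Motivations.} L. Fern\'andez Su\'arez, P. Ghienne, T. Kahl and L. Vandembroucq extended the linear bound to all maps in \cite{FGKV06}. It is written $\msecat$ in general and $\MTC$ for the diagonal. The following questions arose from that paper and from \cite{JMP12,IS10}; see the survey \cite{Car18}.
\begin{enumerate}
\item Does Hess's theorem hold for topological complexity, that is, is $\TC(X_\Q) = \MTC(X)$?
\item Is rational topological complexity additive? In particular, does it satisfy Ganea's formula $\TC(X_\Q \times S^n_\Q) = \TC(X_\Q) + \TC(S^n)$?
\item Does $\TC$ agree with the \textit{monoidal} topological complexity $\TC^M$, in which the motion from a point to itself must be constant? This is the conjecture of N. Iwase and M. Sakai.
\end{enumerate}

To our knowledge, only partial answers were available. The first question has a positive answer for formal spaces by L. Lechuga and A. Murillo \cite{LM07}, and $\TC$ was computed for some families of elliptic spaces in \cite{HRV23}. J. Carrasquel-Vera characterized $\TC(X_\Q)$ by a non-linear condition on a model of $X$ in \cite{Car17}. On the linear side, $\MTC$ is additive by \cite{CPV18}, and it is detected in cohomology for Poincar\'e duality spaces by \cite{CKV16}. The third question was answered by A. Dranishnikov when the dimension is small compared to the connectivity and to $\TC$ \cite{Dra14}, and its analogues for some weaker invariants were proved in \cite{CGV14}.

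\medskip

The first question has no formal answer. An example of D. Stanley \cite{Sta00} shows that $\secat$ and $\msecat$ can differ for maps of rational spaces, because $\lambda^2+1=0$ has no rational solution.

\medskip

\textbf{Framework and methods.} We borrow the language in which V. Roca i Lucio builds the integration theory of \cite{RiL22}. One gives up base points and works directly with non-augmented algebras. Their Koszul duals are \textit{curved} $\mathcal{L}_\infty$-algebras, which may acquire Maurer--Cartan elements only after a base change. The convolution algebras among them are \textit{absolute}, so that infinite sums of operations make sense without a topology. A fibrewise join is such a non-augmented algebra, and its sections are the Maurer--Cartan elements of a curved convolution algebra. We use this terminology rather than the model structures of \cite{RiL22}, and the proofs can be read independently of that paper.

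\medskip

We do not solve the Maurer--Cartan equation term by term. We look instead for a vector field whose flow contracts towards a solution. Vector fields are governed by linear equations, which make sense before any solution is known. We construct ours as an infinite sum in a convolution algebra. The obstructions vanish by a count of degrees, carried out after base change to the total space of the fibration, where the join does have a section. This count is close to the word-length estimates behind Hess's theorem \cite[Section 29]{FHT01}, and to the way R. Burklund builds multiplications on quotients in \cite{Bur22}. Splitting a model into eigenspaces goes back to D. Sullivan \cite{Sul77}.

\medskip

The construction needs a module retraction that is compatible with the tautological section over the total space. For general maps this is a real restriction. A duality argument shows that for the diagonals of a finite complex it can always be arranged.

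\medskip

\textbf{Main results.} We answer the three questions for rationalizations of finite complexes.

\begin{theoremintro}[Theorem \ref{thm: TC}]\label{A}
Let $X$ be a simply connected space with finite dimensional rational cohomology. For all $r \geq 2$,
\[
\TC_r(X_\Q) = \TC^M_r(X_\Q) = \MTC_r(X)~.
\]
\end{theoremintro}

The known properties of the module invariant therefore pass to topological complexity itself.

\begin{theoremintro}[Theorem \ref{thm: additivity}]
Let $X$ and $Y$ be simply connected spaces with finite dimensional rational cohomology. For all $r \geq 2$,
\[
\TC_r(X_\Q \times Y_\Q) = \TC_r(X_\Q) + \TC_r(Y_\Q)~.
\]
\end{theoremintro}

We also show that a closed simply connected manifold has rational topological complexity at least that of any simply connected manifold onto which it maps with non-zero degree.

\medskip

The non-linear part of the proof applies to every map. It concerns the \textit{relative category} of J.-P. Doeraene and M. El Haouari \cite{DE13a}, of which $\cat$ and $\TC^M$ are special cases.

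\begin{theoremintro}[Theorem \ref{thm: relcat}]\label{C}
Let $f$ be a map between simply connected rational spaces of finite type. Then $\relcat(f) = \mrelcat(f)$. Consequently,
\[
\msecat(f) \leq \secat(f) \leq \msecat(f)+1~.
\]
\end{theoremintro}

For the inclusion of a point this is Hess's theorem, and Stanley's example shows that the last bound is sharp. Theorem \ref{A} does not extend to all maps with a homotopy retraction, contrary to a conjecture made in \cite{DE13b}; see Example \ref{ex: DEH}. We claim nothing about the integral Iwase--Sakai conjecture. For spaces of finite type with infinite dimensional cohomology we only obtain Theorem \ref{C}.

\subsection*{Conventions}
The ground field is $\Q$, and differentials have degree $+1$. A cdga is a unital, non-negatively graded commutative dg algebra, and an $R$-algebra is a cdga under $R$. No augmentation is assumed. Modules are $\mathbb{Z}$-graded dg modules, and $\DD(R)$ is their derived category. Undecorated tensor products are taken over $R$, and $(-)^*$ is the $\Q$-linear dual. Spaces have the homotopy type of CW complexes. We freely use the equivalence between simply connected rational spaces of finite type and their Sullivan models, see \cite{BG76,FHT01}.

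\section{Sections as Maurer--Cartan elements}
This section attaches to a relative Sullivan algebra a curved algebra whose Maurer--Cartan elements are its retractions. It then gives a criterion for the existence of such an element.

\subsection{The curved convolution algebra of a fibration}
Let $R$ be a cdga and let $P = (R \otimes_\Q \Lambda Z, d)$ be a relative Sullivan algebra. For $z$ in $Z$, write $dz = \sum_{n \geq 0} d_n z$ with $d_n z$ in $R \otimes_\Q \Lambda^n Z$.

\begin{Definition}[Curved convolution algebra]
Let $S$ be an $R$-algebra. The \textit{curved convolution algebra} $\g(P,S)$ is the graded vector space $\Hom_\Q(Z,S)$. Its operation of arity $n$ precomposes the symmetrized product of $n$ maps with $-d_n$. In arity one, the differential of $S$ is added.
\end{Definition}

The curvature is $-d_0$. By the Sullivan condition, only finitely many rooted trees of operations of arities different from one act non-trivially on a given $z$. Hence $\g(P,S)$ is a curved absolute $\mathcal{L}_\infty$-algebra, for the same reason as the convolution algebras of \cite[Section 4.1]{RiL22}. Extend an element $\alpha$ of degree zero to a morphism of graded $R$-algebras $P \to S$. The Maurer--Cartan equation for $\alpha$ then reads
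\[
d\alpha(z) = \sum_{n \geq 0} \alpha(d_n z)~.
\]
So the Maurer--Cartan elements of $\g(P,S)$ are the morphisms of $R$-algebras $P \to S$. If $P$ models a fibration, those of $\g(P,R)$ model its sections.

\begin{Example}
Let $R = \Q[x]$ and $P = R \otimes_\Q \Lambda(y,z)$, with $x$ and $y$ closed of degree $2$ and $dz = x^2+y^2$. As a module, $P$ is quasi-isomorphic to $R \oplus Ry$, so it retracts onto $R$. The Maurer--Cartan equation for $\alpha(y) = \lambda x$ is $\lambda^2+1=0$, which can be solved only after a base change. This is essentially the example of \cite{Sta00}. It is also a graded form of the curved model of the $\mathbb{R}$-algebra $\mathbb{C}$ given in \cite[Section 4.2]{RiL22}.
\end{Example}

\subsection{Euler fields}

\begin{Definition}[Euler field]
An \textit{Euler field} on $P$ is an $R$-linear derivation $\theta: P \to P$ of degree zero which commutes with $d$, such that $\mathrm{H}(\theta)$ is idempotent and $\mathrm{H}(R) \to \mathrm{H}(P)$ is an isomorphism onto the kernel of $\mathrm{H}(\theta)$.
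\end{Definition}

\begin{theorem}\label{thm: Euler}
Suppose that $P$ is finite dimensional in each degree and has an Euler field $\theta$. Then $\g(P,R)$ has a Maurer--Cartan element $\rho: P \to R$. It can be chosen so that every morphism of $R$-algebras $\varepsilon: P \to S$ with $\varepsilon\theta = 0$ is homotopic, under $R$, to the composite of $\rho$ with the unit $R \to S$.
\end{theorem}

\begin{proof}
The complex $P$ is the direct sum of its primary components under $\theta$, and their cohomologies are the primary components of $\mathrm{H}(P)$. For an integer $n \geq 0$, let $P_n$ be the generalized eigenspace of eigenvalue $n$. Since $\theta$ is a derivation which kills $R$, we have $P_n P_{n'} \subset P_{n+n'}$ and $R \subset P_0$. So $\bigoplus_{n \geq 0} P_n$ is a subalgebra, and $\bigoplus_{n \geq 1} P_n$ is a dg ideal in it. We get morphisms of $R$-algebras
\[
P \longleftarrow \bigoplus_{n \geq 0} P_n \longrightarrow P_0 \longleftarrow R~.
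\]
The left arrow is a quasi-isomorphism because $\mathrm{H}(\theta)$ is idempotent. The right arrow is one because the kernel of $\mathrm{H}(\theta)$ is $\mathrm{H}(R)$. In the category of $R$-algebras, $P$ is cofibrant and every object is fibrant. Hence this zig-zag is represented by a morphism $\rho: P \to R$.

If $\varepsilon\theta = 0$, then $\varepsilon$ kills $P_n$ for $n \geq 1$, since $\theta$ is invertible on $P_n$. The whole zig-zag is then a diagram of $R$-algebras over $S$, which proves the last assertion.
\end{proof}

\begin{Remark}
Over $\mathbb{R}$, the middle arrow is the limit of $e^{-t\theta}$ as $t \to \infty$. In this sense $\rho$ is the point towards which the flow of $\theta$ contracts.
\end{Remark}

\section{Fibrewise joins}
We now fix a commutative model of the iterated join and recall the invariants that it defines. The model has a second grading, by the degree of differential forms in the join coordinates. The main point of the section is a vanishing result for this grading.

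\subsection{Sectional and relative category}
Let $f: Y \to X$ be a map. Set $J_0 = Y$, and let $J_m$ be the homotopy pushout of
\[
Y \longleftarrow Y \times^h_X J_{m-1} \longrightarrow J_{m-1}~.
\]
The map $f$ factors as the inclusion $\alpha_m: Y \to J_m$ followed by a projection $p_m: J_m \to X$. The homotopy fibre of $p_m$ is the join of $m+1$ copies of the homotopy fibre of $f$.

\begin{Definition}[{\cite{Sch66,DE13a}}]
The \textit{sectional category} $\secat(f)$ is the least $m$ such that $p_m$ has a homotopy section $s$. The \textit{relative category} $\relcat(f)$ is the least $m$ such that $s$ can be chosen with $sf \simeq \alpha_m$. For the diagonal $\Delta_r: X \to X^r$, these numbers are written $\TC_r(X)$ and $\TC^M_r(X)$.
\end{Definition}

It is shown in \cite{CGV14} that $\TC^M_2$ is the monoidal topological complexity of \cite{IS10}.

\subsection{A model of the join}
Until the end of Section \ref{sec: relcat}, $X$ and $Y$ are simply connected rational spaces of finite type. Let $R$ be the minimal model of $X$, and let $R \to E = R \otimes_\Q \Lambda U$ be the minimal relative Sullivan model of $f$. The space $U$ is of finite type and lies in positive degrees.

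\medskip

Let $\Omega = \Q[t,dt]$, and let $\Omega_0$, $\Omega_1$ and $\Omega_{01}$ be the ideals of forms that vanish at $0$, at $1$, and at both points. The first two complexes are contractible, and the third is homotopy equivalent to $\Q\, dt$. Set
\[
\Gamma = \{\omega \in \Omega \otimes_\Q E ~|~ \omega(0) \in R\} = R \oplus (\Omega_0 \otimes_\Q E)~, \qquad I = \{\omega \in \Gamma ~|~ \omega(1) = 0\}~.
\]
The unit $R \to \Gamma$ is a quasi-isomorphism, and $\Gamma/I = E$. Evaluation at $0$ gives a map $\iota: I \to R$, which is therefore the homotopy fibre of $R \to E$.

\begin{Definition}[Join algebras]
Set $C_0 = E$ and $\varepsilon_0 = \mathrm{id}_E$. For $m \geq 1$, set
\[
T_m = I \otimes C_{m-1}~, \qquad C_m = \Gamma + T_m ~\subset~ \Gamma \otimes C_{m-1}~.
\]
Let $\varepsilon_m: C_m \to E$ be the evaluation at $t=1$. It is surjective with kernel $T_m$. We write $\oC_m = C_m/R$.
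\end{Definition}

Note that $T_m$ is an ideal not only of $C_m$, but of the larger algebra $\Gamma \otimes C_{m-1}$.

\begin{lemma}\label{lemma: join}\leavevmode
\begin{enumerate}
\item The $R$-modules $\Gamma$, $I$, $C_m$ and $\oC_m$ are cofibrant. For $m \geq 1$, we have
\[
C_m/\Gamma = T_m/I = I \otimes \oC_{m-1}~, \qquad \oC_m \cong (\Omega_0 \otimes_\Q E) \oplus (I \otimes \oC_{m-1})~.
\]
\item The homotopy fibre of $R \to C_m$ is $\iota^{\otimes (m+1)}: I^{\otimes (m+1)} \to R$. For $m \geq 1$, the homotopy fibre of $I \to T_m$ is $I \otimes \iota^{\otimes m}: I^{\otimes(m+1)} \to I$.
\item The diagram $R \to C_m \to E$ is a model of $Y \to J_m \to X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The modules $E$ and $E/R$ are semifree. So $\Gamma$ is cofibrant, and so is $I$, which is an extension of $R$ by $\Omega_{01} \otimes_\Q E$. Assume that $\oC_{m-1}$ is cofibrant. Then $R \to C_{m-1}$ and $I \to \Gamma$ are split injections of graded modules. It follows that $\Gamma \cap T_m = I$, which gives the first formula. The composite
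\[
C_m \subset \Gamma \otimes C_{m-1} \longrightarrow (\Gamma/R) \otimes E \longrightarrow \Gamma/R~,
\]
built from $\varepsilon_{m-1}$ and the action of $E$ on $\Gamma/R = \Omega_0 \otimes_\Q E$, induces a retraction of $\Gamma/R \to \oC_m$. This gives the second formula, and shows that $\oC_m$ and $C_m$ are cofibrant.

(2) The case $m=0$ was noted above. The map $I \to T_m$ is obtained by tensoring $R \to C_{m-1}$ with $I$, so by induction its homotopy fibre is $I \otimes \iota^{\otimes m}$. The injections $I \to T_m$ and $\Gamma \to C_m$ have the same cokernel. Hence the homotopy fibre of the second is that of the first, composed with $I \to \Gamma \simeq R$.

(3) The algebra $C_m$ is the pullback of $E \to E \otimes C_{m-1} \leftarrow \Gamma \otimes C_{m-1}$. The right arrow is surjective, and $C_{m-1} \to \Gamma \otimes C_{m-1}$ is a quasi-isomorphism. So $C_m$ is the homotopy pullback of $E \to E \otimes C_{m-1} \leftarrow C_{m-1}$. By induction and the Eilenberg--Moore theorem, $E \otimes C_{m-1}$ models $Y \times^h_X J_{m-1}$. Finally, polynomial forms take homotopy pushouts to homotopy pullbacks.
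\end{proof}

\begin{Definition}[Module invariants]
We write $\msecat(f)$ for the least $m$ such that $\iota^{\otimes(m+1)} = 0$ in $\DD(R)$, and $\mrelcat(f)$ for the least $m$ such that $I \otimes \iota^{\otimes m} = 0$ in $\DD(R)$. For a simply connected space $X$ of finite type, $\MTC_r(X)$ is the value of $\msecat$ on the diagonal $\Delta_r$ of $X_\Q$.
\end{Definition}

By Lemma \ref{lemma: join}, the first condition says that $R \to C_m$ has a retraction in $\DD(R)$, which is the definition of \cite{FGKV06}. For $m \geq 1$, the second says that $I \to T_m$ has one. Both can be tested on any model of $f$, using derived tensor products. The definitions give
\begin{equation}\label{eq: easy}
\msecat(f) \leq \secat(f) \leq \relcat(f)~, \qquad \mrelcat(f) \leq \msecat(f)+1~.
\end{equation}

\subsection{Purity after base change}

\begin{Definition}[Bigraded modules]
A \textit{bigraded module} over $R$ is a dg module $M$ with a decomposition $M = \bigoplus_p M^{(p)}$ into graded submodules, such that $d = d' + \delta$, where $d'$ preserves $p$ and $\delta$ raises it by one. We call $p$ the \textit{form degree}. An $R$-linear map of degree $i$ between bigraded modules is \textit{strict} if it raises the form degree by $i$ and commutes with $d'$ in the graded sense.
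\end{Definition}

Since $d'$ and $\delta$ anticommute, strict maps form a subcomplex $\hom_R(M,N)$ of $\Hom_R(M,N)$. They are closed under composition and tensor products. A \textit{strict equivalence} is a homotopy equivalence in which the two maps and the two homotopies are strict. The same definitions apply over $E$.

\medskip

We put $R$, $E$ and $t$ in form degree zero, and $dt$ in form degree one. All the modules of the previous subsection are then bigraded. Their products and the isomorphisms of Lemma \ref{lemma: join}(1) are strict.

\begin{Definition}[Pure modules]
A bigraded $R$-module $M$ is \textit{pure of weight} $p$ if $E \otimes M$ is strictly equivalent, over $E$, to a bigraded $E$-module concentrated in form degree $p$.
\end{Definition}

\begin{lemma}\label{lemma: pure}
A tensor product of pure modules is pure, and the weights add. The modules $\Gamma$, $I$ and $\oC_m$ are pure of weights $0$, $1$ and $m$.
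\end{lemma}

\begin{proof}
The first assertion follows from $E \otimes M \otimes N = (E \otimes M) \otimes_E (E \otimes N)$. The module $\Gamma$ is strictly equivalent to $R$, because $\Omega_0$ is contractible. As a dg module over its first factor, $E \otimes E$ is the direct sum of $E \otimes 1$ and the kernel $L$ of the multiplication. Therefore
\[
E \otimes I \cong (\Omega_1 \otimes_\Q E) \oplus (\Omega_{01} \otimes_\Q L)~,
\]
which is strictly equivalent to $\Q\, dt \otimes_\Q L$. Finally, Lemma \ref{lemma: join}(1) shows that $\oC_m$ is strictly equivalent to $I^{\otimes m} \otimes \oC_0$, and $\oC_0$ lies in form degree zero.
\end{proof}

\begin{Proposition}\label{prop: vanishing}
Let $M$ and $N$ be pure of weights $p$ and $q$, and let $j \geq 0$. Then
\[
\mathrm{H}^i \hom_R(M, C_j \otimes N) = 0 \quad \text{for all } i > j+q-p~.
\]
\end{Proposition}

\begin{proof}
For $j=0$, the complex is $\hom_E(E \otimes M, E \otimes N)$. By purity, it is homotopy equivalent to a complex concentrated in degree $q-p$.

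Let $j \geq 1$. The map $e \mapsto te$ is a strict section of $\varepsilon_j: C_j \to E$, although it is not a chain map. We therefore have a short exact sequence of complexes
\[
0 \to \hom_R(M, C_{j-1} \otimes I \otimes N) \to \hom_R(M, C_j \otimes N) \to \hom_R(M, E \otimes N) \to 0~.
\]
Since $I \otimes N$ is pure of weight $q+1$, the result follows by induction on $j$.
\end{proof}

\section{Rational relative category}\label{sec: relcat}
In this section we turn a module retraction into an Euler field. The intermediate notion is that of an $\infty$-derivation, which is recalled in the Appendix.

\subsection{A universal $\infty$-derivation}
Fix $m \geq 1$, and write $C = C_m$ and $S = \Gamma \otimes C_{m-1}$. The algebra $C$ need not be augmented over $R$. It becomes augmented after base change to $S$, through the inclusion $C \subset S$. We let $C$ act on $S \otimes \oC$ through this inclusion.

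\begin{Proposition}\label{prop: universal}
The map $C \to S \otimes \oC$ given by $c \mapsto 1 \otimes \bar c$ is the linear part of an $\infty$-derivation.
\end{Proposition}

\begin{proof}
Give the suspension $s$ both degree $-1$ and form degree $-1$. Then $s\oC$ is pure of weight $m-1$. The Hochschild coboundary $b$ takes strict maps to strict maps, because the product of $C$ and its action on $S \otimes \oC$ are strict.

We construct strict maps $\varphi_k: (s\oC)^{\otimes k} \to S \otimes \oC$ of degree one which satisfy
\[
\partial \varphi_k + b\varphi_{k-1} = 0~,
\]
starting from $\varphi_0 = 0$ and $\varphi_1(s\bar c) = 1 \otimes \bar c$. Let $k \geq 2$, and suppose that the maps up to $\varphi_{k-1}$ have been found. Then
\[
\partial b \varphi_{k-1} = -b\partial\varphi_{k-1} = b^2\varphi_{k-2} = 0~,
\]
so $b\varphi_{k-1}$ is a cocycle of degree $2$ in
\[
\hom_R\left((s\oC)^{\otimes k},~ C_{m-1} \otimes (\Gamma \otimes \oC)\right)~.
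\]
By Lemma \ref{lemma: pure}, the source is pure of weight $k(m-1)$, and $\Gamma \otimes \oC$ is pure of weight $m$. By Proposition \ref{prop: vanishing}, this complex has no cohomology in degrees greater than
\[
(m-1) + m - k(m-1) = 1 - (k-2)(m-1) \leq 1~.
\]
So $b\varphi_{k-1}$ is a coboundary, and $\varphi_k$ exists. The infinite sum $\sum_k \varphi_k$ is the required $\infty$-derivation.
\end{proof}

\subsection{From module retractions to sections}

\begin{theorem}\label{thm: relcat}
Let $f: Y \to X$ be a map between simply connected rational spaces of finite type. Then $\relcat(f) = \mrelcat(f)$, and $\msecat(f) \leq \secat(f) \leq \msecat(f)+1$.
\end{theorem}

\begin{proof}
By \eqref{eq: easy}, the second assertion follows from the first. Both $\relcat(f)$ and $\mrelcat(f)$ vanish exactly when $f$ is an equivalence. So let $m \geq 1$, and keep the notation $C$ and $S$. Write $T = T_m$, and let $\pi: C \to \oC$ be the projection. In the first four steps we assume that $\mrelcat(f) \leq m$.

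\medskip

\textit{Step 1: an idempotent.} By assumption, the sequence $I \to T \to T/I$ splits in $\DD(R)$. The map $\oC \to C/\Gamma = T/I$ is a quasi-isomorphism, and $\oC$ is cofibrant. Hence there is an $R$-linear chain map $\sigma: \oC \to T$ such that $\pi\sigma$ is homotopic to the identity. In particular $\mathrm{H}(\pi)$ is surjective, so $\mathrm{H}(R)$ injects into $\mathrm{H}(C)$. The map $\sigma\pi$ induces an idempotent of $\mathrm{H}(C)$ whose kernel is $\mathrm{H}(R)$.

\medskip

\textit{Step 2: a derivation.} Since $T$ is an $S$-module, $\sigma$ extends to an $S$-linear chain map $S \otimes \oC \to T$. Composing it with the $\infty$-derivation of Proposition \ref{prop: universal}, we get an $\infty$-derivation from $C$ to $T$ with linear part $\sigma\pi$.

Let $\zeta: P' = R \otimes_\Q \Lambda Z \to C$ be the minimal relative Sullivan model. The fibre of $p_m$ is a join of at least two connected spaces of finite type. So $Z$ is of finite type and lies in degrees $\geq 2$. Pull the $\infty$-derivation back along $\zeta$ and apply Lemma \ref{lemma: HKR}. This gives an $R$-linear derivation $\theta': P' \to T$ of degree zero, which is a chain map homotopic to $\sigma\pi\zeta$.

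\medskip

\textit{Step 3: an Euler field.} Let $U'$ be a copy of $U$, and set $P = P' \otimes_\Q \Lambda(U' \oplus dU')$. This algebra is finite dimensional in each degree. Extend $\zeta$ to $P$ by sending the copy of $u \in U$ to $tu \in \Gamma$. Then $\zeta$ is still a quasi-isomorphism, and $\varepsilon = \varepsilon_m\zeta: P \to E$ is surjective. Extend $\theta'$ to a derivation $P \to T$ that kills $U'$ and $dU'$. It is still a chain map, and it still induces the same map as $\sigma\pi\zeta$ in cohomology.

By the five lemma, $\zeta: \ker(\varepsilon) \to T$ is a quasi-isomorphism of $P$-modules. The module of K\"ahler differentials of $P$ over $R$ is semifree, so
\[
\mathrm{Der}_R(P,\ker(\varepsilon)) \longrightarrow \mathrm{Der}_R(P,T)
\]
is also a quasi-isomorphism. We obtain an $R$-linear derivation $\theta$ of $P$ of degree zero which commutes with $d$, such that $\varepsilon\theta = 0$ and $\zeta\theta$ is homotopic to $\theta'$. By Step 1, it is an Euler field.

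\medskip

\textit{Step 4: a section.} Theorem \ref{thm: Euler} gives a morphism of $R$-algebras $\rho: P \to R$ whose composite with $R \to E$ is homotopic to $\varepsilon$. The space $J_m$ is simply connected, rational and of finite type, since this holds for the base and the fibre of $p_m$. By Lemma \ref{lemma: join}(3), $\rho$ is realized by a map $s: X \to J_m$ with $p_m s \simeq \mathrm{id}$ and $sf \simeq \alpha_m$. Thus $\relcat(f) \leq m$.

\medskip

\textit{Step 5: the converse.} Suppose now that such a map $s$ is given. We may assume that $f$ is a cofibration, that $p_m$ is a fibration and that $p_m\alpha_m = f$. By homotopy extension, we arrange that $sf = \alpha_m$. Then $p_m s$ is a map under $Y$ and a homotopy equivalence. Since $f$ is a cofibration, it has a homotopy inverse under $Y$. After precomposing $s$ with this inverse, $p_m s$ is homotopic to the identity relative to $Y$. Lifting this homotopy relative to $Y$ makes $s$ a strict section with $sf = \alpha_m$.

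On polynomial forms, $s$ now exhibits the kernel of $f^*$ as a retract of the kernel of $\alpha_m^*$, as modules over the forms on $X$. These kernels represent $I$ and $T$. So $\mrelcat(f) \leq m$.
\end{proof}

\begin{Remark}
The weaker hypothesis $\msecat(f) \leq m$ only gives a map $\sigma$ with values in $C$. Step 2 then fails, because $C$ is not an $S$-module.
\end{Remark}

\section{Topological complexity}
It remains to compare the two module invariants. We show that they agree for the diagonals of a finite complex, and then draw the consequences. In this section, tensor products over $R$ are derived.

\subsection{Duality for diagonals}
Let $F$ be a finite dimensional cdga with $F^0 = \Q$ and $F^1 = 0$, and let $\phi: F \to B$ be a morphism of cdgas. Set $R = B \otimes_\Q F$. Let $\mu: R \to B$ be given by $\mu(b \otimes x) = b\phi(x)$, and let $\iota: K \to R$ be the inclusion of its kernel.

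\medskip

As a dg $B$-module, $R$ is the direct sum of $B$ and $K \cong B \otimes_\Q (F/\Q)$. So $R$ and $K$ are semifree of finite rank over $B$. For an $R$-module $M$, write $M^\vee = \Hom_B(M,B)$, and set $D = R^\vee$. There is an exact sequence of $R$-modules
\begin{equation}\label{eq: dual}
0 \longrightarrow B \longrightarrow D \longrightarrow K^\vee \longrightarrow 0~.
\end{equation}
The \textit{evaluation} $\mathrm{ev}: K \otimes K^\vee \to D$ is induced by the pairing that sends $(k,\lambda)$ to the functional $x \mapsto \pm\lambda(kx)$. It has the following two properties.
\begin{enumerate}
\item[(a)] Its composite with $K \otimes D \to K \otimes K^\vee$ is the action map $\iota \otimes D: K \otimes D \to D$.
\item[(b)] Its adjoint $K \to \mathbb{R}\!\Hom_R(K^\vee,D) \simeq \Hom_B(K^\vee,B)$ is the biduality isomorphism. Hence a morphism $g: M \to K$ in $\DD(R)$ vanishes if and only if $\mathrm{ev} \circ (g \otimes K^\vee)$ does.
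\end{enumerate}

\begin{lemma}\label{lemma: ev}
In $\DD(R)$, the evaluation factors through $\iota \otimes D: K \otimes D \to D$.
\end{lemma}

\begin{proof}
Base change along $\phi \otimes \mathrm{id}: F \otimes_\Q F \to R$ is a symmetric monoidal functor of derived categories. It takes the objects $K$, $K^\vee$, $D$ and the maps $\iota$, $\mathrm{ev}$ attached to $\mathrm{id}_F$ to those attached to $\phi$, because these objects are semifree of finite rank over the first factor. So we may assume that $B = F$ and $\phi = \mathrm{id}$.

The cofibre of $\iota \otimes D$ is the map $q = \mu \otimes D: D \to B \otimes D$, and we must show that $q \circ \mathrm{ev} = 0$. By (a), this composite vanishes on $K \otimes D$. By \eqref{eq: dual}, it therefore factors through a morphism
\[
(K \otimes B)[1] \longrightarrow B \otimes D~.
\]
We show that every such morphism is zero. The module $D = B \otimes_\Q F^*$ is induced from the module $F^*$ over the second factor of $R$. Hence $B \otimes D \simeq B \otimes^{\mathbb{L}}_F F^* = B^*$, where $R$ acts through $\mu$. By adjunction,
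\[
\Hom_{\DD(R)}\left((K \otimes B)[1], B^*\right) \cong \mathrm{H}^1(K \otimes B \otimes B)^*~.
\]
We have $R^0 = \Q$ and $R^1 = 0$. So a module concentrated in degrees $\geq n$ has a semifree resolution with generators in degrees $\geq n$. The module $K$ lies in degrees $\geq 2$, and $B$ lies in degrees $\geq 0$. The group above therefore vanishes.
\end{proof}

\begin{Proposition}\label{prop: diagonal}
Let $m \geq 0$. If $\iota^{\otimes(m+1)} = 0$ in $\DD(R)$, then $\iota^{\otimes m} \otimes K: K^{\otimes(m+1)} \to K$ is also zero.
\end{Proposition}

\begin{proof}
By (b), it is enough to show that $\iota^{\otimes m} \otimes \mathrm{ev}: K^{\otimes m} \otimes K \otimes K^\vee \to D$ vanishes. By Lemma \ref{lemma: ev}, we can write $\mathrm{ev} = (\iota \otimes D) \circ e$. Then
\[
\iota^{\otimes m} \otimes \mathrm{ev} = (\iota^{\otimes(m+1)} \otimes D) \circ (K^{\otimes m} \otimes e) = 0~. \qedhere
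\]
\end{proof}

\begin{theorem}\label{thm: TC}
Let $X$ be a simply connected space with finite dimensional rational cohomology. For all $r \geq 2$,
\[
\TC_r(X_\Q) = \TC^M_r(X_\Q) = \MTC_r(X)~.
\]
\end{theorem}

\begin{proof}
Dividing the minimal model of $X$ by an acyclic ideal that contains all sufficiently high degrees, we get a finite dimensional model $A$ with $A^0 = \Q$ and $A^1 = 0$. The diagonal $\Delta_r$ of $X_\Q$ is modelled by the multiplication $A^{\otimes_\Q r} \to A$. This is the map $\mu$ above, for $B = A$ and $F = A^{\otimes_\Q (r-1)}$, with $\phi$ the multiplication. Its kernel $K$ represents the homotopy fibre $I$. By \eqref{eq: easy}, Theorem \ref{thm: relcat} and Proposition \ref{prop: diagonal},
\[
\msecat(\Delta_r) \leq \secat(\Delta_r) \leq \relcat(\Delta_r) = \mrelcat(\Delta_r) \leq \msecat(\Delta_r)~. \qedhere
\]
\end{proof}

\begin{Remark}
Here $R$ is finite dimensional, and $K^{\otimes(m+1)}$ has an explicit semifree model of finite type, given by the bar resolution. The inequality $\TC_r(X_\Q) \leq m$ is thus equivalent to the solvability of a finite linear system. In particular, $\TC_r(X_\Q)$ can be computed algorithmically from $A$.
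\end{Remark}

\subsection{Products and manifolds}
The next two results are known for the module invariant, by \cite{CPV18} and \cite{CKV16} respectively, following the method of \cite{FHL98}. We include the short arguments.

\begin{theorem}\label{thm: additivity}
Let $X$ and $Y$ be simply connected spaces with finite dimensional rational cohomology. For all $r \geq 2$,
\[
\TC_r(X_\Q \times Y_\Q) = \TC_r(X_\Q) + \TC_r(Y_\Q)~.
\]
In particular, $\TC(X_\Q \times S^n_\Q) = \TC(X_\Q) + \TC(S^n)$ for all $n \geq 2$.
\end{theorem}

\begin{proof}
The inequality $\leq$ is the product inequality for sectional category, see \cite{Sch66,Far03}. For the other one, choose finite dimensional models as in the proof of Theorem \ref{thm: TC}. Let $\iota: K \to R$, $\iota': K' \to R'$ and $\iota'': K'' \to R \otimes_\Q R'$ be the kernels attached to $X$, $Y$ and $X \times Y$. Set $a = \MTC_r(X)$ and $a' = \MTC_r(Y)$, so that $\iota^{\otimes a}$ and $(\iota')^{\otimes a'}$ are non-zero.

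Since $R$ is finite dimensional, $\Hom_{\DD(R)}(M,R) \cong \mathrm{H}^0(M \otimes R^*)^*$ for every module $M$. The same holds over $R'$ and over $R \otimes_\Q R'$. By the K\"unneth formula, the external product of $\iota^{\otimes a}$ and $(\iota')^{\otimes a'}$ is non-zero. It factors through $(\iota'')^{\otimes(a+a')}$, because $K''$ contains both $K \otimes_\Q R'$ and $R \otimes_\Q K'$. So $\MTC_r(X \times Y) \geq a+a'$, and Theorem \ref{thm: TC} gives the formula.

For the last assertion, recall that both $\TC(S^n)$ and $\TC(S^n_\Q)$ equal $1$ for odd $n$ and $2$ for even $n$, see \cite{Far03,LM07}.
\end{proof}

\begin{Corollary}
Let $M$ be a closed simply connected $n$-manifold. Then $\TC_r(M_\Q)$ is the least $m$ such that the top cohomology class of $M^r$ has non-zero image in $\mathrm{H}^{rn}(J_m;\Q)$, where $J_m$ is the join attached to $\Delta_r$. If $M \to N$ is a map of non-zero degree between two such manifolds, then $\TC_r(M_\Q) \geq \TC_r(N_\Q)$.
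\end{Corollary}

\begin{proof}
Poincar\'e duality gives $R \simeq R^*[-rn]$ in $\DD(R)$. So a morphism with target $R$ vanishes if and only if it vanishes on $\mathrm{H}^{rn}$. The first assertion now follows from Lemma \ref{lemma: join} and Theorem \ref{thm: TC}.

A map $M \to N$ induces a map of joins covering $M^r \to N^r$. If its degree is non-zero, the top class of $N^r$ pulls back to a non-zero multiple of the top class of $M^r$. Hence the former survives in the $m$-th join whenever the latter does.
\end{proof}

\subsection{Other maps with a retraction}
A diagonal has a retraction, and Doeraene and El Haouari conjectured in \cite{DE13b} that $\secat(f) = \relcat(f)$ for every map $f$ with a homotopy retraction. The following example, which we have not seen recorded, shows that this is false. So Proposition \ref{prop: diagonal} uses more than the splitting of $\mu$.

\begin{Example}\label{ex: DEH}
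Let $X = \mathbb{C}P^2 \vee (S^5 \times S^2)$. Let $f: S^5 \to X$ be the sum of the inclusion of $S^5$ and the Hopf map $\gamma: S^5 \to \mathbb{C}P^2$. Collapsing $\mathbb{C}P^2$ and projecting to $S^5$ gives a homotopy retraction of $f$. We have $\secat(f) \leq \cat(X) = 2$.

The top cell of $S^5 \times S^2$ is attached by a Whitehead product, and in the cofibre of $f$ the inclusion of $S^5$ becomes homotopic to $-\gamma$. This cofibre is therefore homotopy equivalent to
\[
(\mathbb{C}P^2 \vee S^2) \cup_{[\gamma,\, \mathrm{id}_{S^2}]} e^7~.
\]
J.-M. Lemaire and F. Sigrist proved in \cite{LS81} that this space has rational category $3$. By \cite{DE13a}, the category of the cofibre of a map is at most its relative category. So $\relcat(f) \geq 3$. The same two bounds hold for the rationalization of $f$.
\end{Example}

\appendix
\section{$\infty$-derivations of non-augmented algebras}
Let $C$ be an $R$-algebra with injective unit, write $\oC = C/R$, and let $M$ be a dg $C$-module, viewed as a symmetric bimodule. The suspension $s$ has degree $-1$. The normalized Hochschild cochains of positive arity form the complex
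\[
\CH(C,M) = \prod_{k \geq 1} \Hom_R\left((s\oC)^{\otimes k}, M\right)~.
\]
Its differential is $\partial + b$. Here $\partial$ is induced by the differentials of $C$ and $M$, and $b$ is the Hochschild coboundary, which raises the arity $k$ by one. We have $\partial^2 = b^2 = \partial b + b\partial = 0$.

\begin{Definition}[$\infty$-derivation]
An \textit{$\infty$-derivation} from $C$ to $M$ is a cocycle $\varphi = \sum_k \varphi_k$ of degree one in $\CH(C,M)$. Its \textit{linear part} is the chain map $C \to M$ given by $c \mapsto \varphi_1(s\bar c)$.
\end{Definition}

An $\infty$-derivation can be pulled back along a morphism of $R$-algebras and pushed forward along a morphism of modules.

\begin{Remark}
Since $C$ is not augmented, its bar construction is only a curved coalgebra, and the convolution algebra with values in $C \oplus M$ is curved. The inclusion $C \to C \oplus M$ is a Maurer--Cartan element. The complex $\CH(C,M)$ is the part of the twisted convolution algebra with values in $M$ and of positive arity.
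\end{Remark}

We use the Hochschild--Kostant--Rosenberg theorem in the following form, see \cite[Section 5.4]{Lod98}. Let $Z$ be a graded vector space, and let $s: \Lambda Z \to \Lambda Z \otimes_\Q \Lambda(sZ)$ be the universal derivation of degree $-1$. Then the map
\[
\kappa\left(a_0[a_1|\cdots|a_k]\right) = \frac{1}{k!}\, a_0\, sa_1 \cdots sa_k
\]
is a quasi-isomorphism from the normalized Hochschild chain complex of $(\Lambda Z,0)$ to $(\Lambda Z \otimes_\Q \Lambda(sZ),0)$.

\begin{lemma}\label{lemma: HKR}
Let $P = R \otimes_\Q \Lambda Z$ be a relative Sullivan algebra with $Z$ in degrees $\geq 2$, and let $M$ be a dg $P$-module. The linear part of any $\infty$-derivation from $P$ to $M$ is chain homotopic to an $R$-linear derivation of degree zero which commutes with the differentials.
\end{lemma}

\begin{proof}
Since $P$ is commutative, $\mathcal{H} = \bigoplus_{k \geq 1} P \otimes (s\overline{P})^{\otimes k}$ is a direct summand of its normalized Hochschild chain complex over $R$, and $\CH(P,M) = \Hom_P(\mathcal{H},M)$. Let $\mathcal{F} = P \otimes_\Q \Lambda^{\geq 1}(sZ)$. Its differential is determined by $ds = -sd$, where $s: P \to \mathcal{F}$ is the universal $R$-linear derivation. The formula above defines a morphism of dg $P$-modules $\kappa: \mathcal{H} \to \mathcal{F}$.

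Filter both sides by the sum of the degree and the arity. The internal differentials raise this number, and the Hochschild boundary preserves it. So $\kappa$ is a quasi-isomorphism on the associated graded complexes. The filtrations are finite in each degree, because $s\overline{P}$ lies in positive degrees. Hence $\kappa$ is a quasi-isomorphism. Both modules are cofibrant over $P$, so it is a homotopy equivalence.

An $\infty$-derivation can thus be written as $\varphi = \psi\kappa + (\partial + b)\beta$, where $\psi$ is a cocycle in $\Hom_P(\mathcal{F},M)$. The composite $\psi \circ s: P \to M$ is an $R$-linear derivation of degree zero and a chain map. In arity one, the equation reads $\varphi_1 = \psi\kappa + \partial\beta_1$. So $\beta_1$ is a homotopy between this derivation and the linear part of $\varphi$.
\end{proof}

\end{document}
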